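\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[A polynomial exponent for bounded VC-dimension]{A polynomial Erd\H{o}s--Hajnal exponent for graphs of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nguyen, Scott and Seymour proved that every $n$-vertex graph of VC-dimension at most $d$ has a clique or stable set of size $n^{c}$, where $c>0$ depends only on $d$. Their value of $c$ is doubly exponentially small in $d$, and Sun, Wang and Zeng recently improved it to $(Cd)^{-d}$. Random graphs show that $c=O(1/d)$.

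We prove that one can take $c=\Omega(d^{-3})$, so the best exponent is polynomial in $1/d$. We also show that, for all $\eps\in(0,1/2)$, such a graph has an induced subgraph on at least $\eps^{O(d^3)}n$ vertices that is $\eps$-sparse or $\eps$-sparse in the complement.

The proof is by iterative sparsification, applied to approximate blow-ups of cographs. It is arranged so that each unit of VC-dimension adds $O(d^2)$ to the reciprocal of the exponent, where earlier proofs multiply it.
\end{abstract}
\maketitle

\section{Introduction}

Graphs are finite and simple, $|G|$ is the number of vertices of $G$, and $N(v)$ is the set of neighbours of a vertex $v$. Logarithms are to base two. A set of vertices is \emph{homogeneous} if it is a clique or a stable set. Erd\H{o}s and Hajnal~\cite{EH} conjectured that excluding any fixed induced subgraph forces a homogeneous set of polynomial size. We are concerned with the degree of this polynomial in one of the main cases where it is known to exist.

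A set $T\subseteq V(G)$ is \emph{shattered} if each of its subsets equals $N(a)\cap T$ for some $a\in V(G)$. The \emph{VC-dimension} of $G$ is the largest size of a shattered set. Classes of bounded VC-dimension include the semi-algebraic graphs of bounded complexity, and more generally the graphs defined by a fixed formula in an NIP structure (see~\cite{CST,FPS}). Fox, Pach and Suk~\cite{FPS} showed that $n$-vertex graphs of bounded VC-dimension have homogeneous sets of size $e^{(\log n)^{1-o(1)}}$. They conjectured a polynomial bound, and this was proved by Nguyen, Scott and Seymour~\cite{density6}:

\begin{theorem}\label{thm:nss}
For every integer $d\ge1$ there exists $c>0$ such that every graph $G$ of VC-dimension at most $d$ has a homogeneous set of size at least $|G|^c$.
\end{theorem}

Let $c(d)$ be the supremum of all such $c$. The proof in~\cite{density6} gives $c(d)\ge 2^{-2^{O(d)}}$. The best previous bound, due to Sun, Wang and Zeng~\cite{SWZ}, is $c(d)\ge (Cd)^{-d}$ for an absolute constant $C$. In the other direction, a standard random construction gives $c(d)\le 6/d$ (see Section~\ref{sec:cor}). These bounds are exponentially far apart, and they leave open:

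\begin{question}\label{q}
Is $c(d)$ bounded below by a polynomial in $1/d$?
\end{question}

Our main result is that it is.

\begin{theorem}\label{thm:main}
For every integer $d\ge1$, every graph $G$ of VC-dimension at most $d$ has a homogeneous set of size at least $|G|^{c}$, where $c=2^{-20}d^{-3}$.
\end{theorem}

We have not optimized the constant, and we do not know the correct power of $d$.

There is also a density version. Say that $Z\subseteq V(G)$ is \emph{$\eps$-restricted} if $G[Z]$ or its complement has maximum degree at most $\eps|Z|$. Fox and Sudakov~\cite{FS} conjectured that excluding an induced subgraph forces $\eps$-restricted sets whose relative size is polynomial in $\eps$. For bounded VC-dimension this was proved in~\cite{density6}. We show that here too the exponent is polynomial in $d$.

\begin{theorem}\label{thm:rodl}
Let $d\ge1$ be an integer and $\eps\in(0,\frac12)$. Every graph $G$ of VC-dimension at most $d$ has an $\eps$-restricted set of size at least $\eps^{b}|G|$, where $b=2^{22}d^3$.
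\end{theorem}

The main theorem can be stated in terms of an excluded configuration. Let $H$ be a bipartite graph with a fixed bipartition $(A,B)$. A \emph{bi-induced copy} of $H$ in $G$ is an injection $V(H)\to V(G)$ that preserves adjacency and nonadjacency between $A$ and $B$. Nothing is required of pairs within $A$ or within $B$.

\begin{theorem}\label{thm:bigraph}
If $G$ contains no bi-induced copy of $H$, then $G$ has a homogeneous set of size at least $|G|^{c}$, where $c=2^{-23}|H|^{-3}$.
\end{theorem}

Our method is the \emph{iterative sparsification} that Nguyen, Scott and Seymour introduced in~\cite{density4} to find new prime graphs satisfying the Erd\H{o}s--Hajnal conjecture. One begins with a structure that is moderately sparse. At each step, either there is a long sequence of sets with almost no errors between them, or a statement about a smaller excluded configuration can be applied to make the structure sparser at polynomial cost. The method also underlies~\cite{density6,SWZ}, and the recent proofs of the conjecture for paths~\cite{HZZ,Nguyen}.

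We borrow three more ideas. Approximate blow-ups of cographs, under the name ``layouts'', come from~\cite{density4}. Partitioning a graph of bounded VC-dimension into sets of near-twins goes back to~\cite{LS,FPS}. The observation that a vertex with neighbours and nonneighbours in many such sets lowers the complexity of the pattern they form is from~\cite{density6}, and was used for VC-dimension directly in~\cite{SWZ}. What is new is a way to combine these ideas so that the losses in the induction on $d$ add up instead of multiplying. The next section explains how.

\section{Layouts, and a sketch of the proof}\label{sec:sketch}

Until Section~\ref{sec:cor}, we fix an integer $d\ge1$ and a non-null graph $G$ of VC-dimension at most $d$. Put
\[
\delta:=2^{-6},\qquad \Delta:=2^{16}d^2,\qquad D:=(d+1)\Delta\le 2d\Delta .
\]
For $a,b\in V(G)$, let $g(a,b)=1$ if $a,b$ are adjacent, and $g(a,b)=0$ otherwise (in particular if $a=b$). For nonempty $B\subseteq V(G)$, let $\mu_B$ be the uniform distribution on $B$. Inequalities between distributions are meant pointwise. If $\emptyset\ne B\subseteq S$, the \emph{depth} of $B$ in $S$ is $\log(|S|/|B|)$. Depths add along nested sets.

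A \emph{cograph} is a graph with no induced four-vertex path. Cographs are closed under taking induced subgraphs and under vertex-substitution. They are perfect, so a $k$-vertex cograph has a homogeneous set of size at least $\sqrt k$.

Let $S\subseteq V(G)$ be nonempty. A \emph{layout in $S$} of \emph{rank} $r$ consists of a cograph $J$ with $k=2^r$ vertices, called the \emph{pattern}, and a nonempty set $B_i\subseteq S$ for each $i\in V(J)$, called a \emph{block}. Blocks need not be disjoint. For distinct $i,j\in V(J)$, let $J(i,j)$ be $1$ or $0$ according as $i,j$ are adjacent or not. Let $\err_{ij}$ be the probability that $g(a,b)\ne J(i,j)$, where $a\in B_i$ and $b\in B_j$ are uniform and independent. We use three quantities:
\begin{itemize}
\item the \emph{depth} of the layout is the largest depth of a block in $S$;
\item its \emph{mean} is the distribution $\frac1k\sum_i\mu_{B_i}$; and
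\item its \emph{error} is $\frac1k\sum_{i\ne j}\err_{ij}$, summed over ordered pairs.
\end{itemize}
Thus, if we pick a random vertex from each block, the error is the expected average degree of the graph of pairs that disagree with the pattern. The following facts will be used freely.
\begin{itemize}
\item Keeping any half of the blocks at most doubles the error.
\item Replacing each block by a subset of at least half its size increases the depth by at most one, and multiplies the error by at most four.
\item For $0\le r'\le r$, some $2^{r'}$ of the blocks form a layout of no larger error (choose them at random).
\end{itemize}

The theorems of the introduction all follow from:

\begin{theorem}\label{thm:layout}
For every integer $N\ge1$, there is a layout in $V(G)$ of rank $N$, depth at most $DN$ and error at most $\delta$.
\end{theorem}

\noindent\emph{Sketch of the proof.} We want to minimize the ratio of depth to rank. Substituting layouts into the blocks of a layout adds ranks and adds depths. But it also multiplies the outer error by the number of inner blocks, so the outer layout must first be made more accurate. Haussler's packing theorem does this, at a cost in depth of $O(d)$ times the rank. On its own this increases the ratio by $O(d)$ each time the rank doubles, and we must stop that growth.

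We use induction on an approximate form of dimension, and show that dimension $j$ allows ratio $(j+1)\Delta$. Suppose we have a layout of rank $\Lambda$ and ratio only slightly more than $j\Delta$. There are two cases.

In the first case, many blocks have subsets, of depth at most $\Delta\Lambda/64$, on which all but a $2^{-2\Lambda}$ fraction of the vertices of the layout have constant adjacency. Passing to these subsets, we can remove almost all the error once and for all. Then we finish by induction on $N$ inside the blocks.

In the second case, we partition a block into sets of near-twins. Some vertex $v$ has both a neighbour and a nonneighbour in at least a $2^{-2\Lambda}$ fraction of these sets. Their union $U$ has approximate dimension $j-1$, because a set shattered within $U$ can be enlarged by $v$. Roughly speaking, the earlier proofs apply induction to a graph with one vertex for each set of near-twins. Those sets are small, and this multiplies the ratio by about $d$. We apply induction to $U$ itself, which is large. This gives a layout of some rank $L$ and ratio $j\Delta$, and we use such layouts to extend the one we have. The rank goes up, the disagreeing pairs become sparser, and we repeat.

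Passing to $U$ costs $O(\Lambda)$ in depth, which we can afford if $L$ is a large multiple of $\Lambda/\Delta$. The near-twins must agree to within about $2^{-2DL}$, so the sets of near-twins have depth $O(dDL)$, and this must be at most $\Delta\Lambda/64$. Both conditions can be met when $\Delta^2$ is a large multiple of $dD$. This is why $\Delta$ has order $d^2$ and $D$ has order $d^3$. It also matters that patterns are cographs throughout. Extracting a homogeneous set halves the rank, so we do it only once, at the end.

\section{Some lemmas about layouts}

The results of this section do not use VC-dimension. When we pass to small subsets of blocks, we will choose them at random so that errors cannot concentrate on them. The following lemma makes this possible.

\begin{lemma}\label{lem:cover}
Let $B$ be a nonempty finite set, and let $\mathcal A$ be a finite set of probability distributions on $B$. Then either
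\begin{itemize}
\item some convex combination of members of $\mathcal A$ is at most $2\mu_B$; or
\item there exists $W\subseteq B$ with $|W|\ge|B|/2$ such that no member of $\mathcal A$ is supported on $W$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\mathcal A\neq\emptyset$ and the first outcome fails. Then the convex hull of $\mathcal A$ can be strictly separated from $\{x\in\mathbb R^B:x\le2\mu_B\}$. Hence there exists $w\in\mathbb R^B$, necessarily nonnegative, with $\langle w,\nu\rangle>2\langle w,\mu_B\rangle$ for all $\nu\in\mathcal A$. Let $W$ be the set of $v\in B$ with $w(v)\le2\langle w,\mu_B\rangle$. No member of $\mathcal A$ is supported on $W$, and $|W|\ge|B|/2$ by Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $S$ have a layout of rank $r$, depth at most $t$ and error at most $\eps$. Suppose that for each block $B$, every $W\subseteq B$ with $|W|\ge|B|/2$ has a layout of rank $r'$, depth at most $t'$ and error at most $\eps'$. Then $S$ has a layout of rank $r+r'$, depth at most $t+t'+1$ and error at most $2^{r'+2}\eps+\eps'$.
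\end{lemma}

\begin{proof}
Let $J$ be the pattern, let $B_i$ $(i\in V(J))$ be the blocks, and put $k=2^r$ and $k'=2^{r'}$. For each $i$, consider the layouts in $B_i$ of rank $r'$, depth at most $t'+1$ and error at most $\eps'$. Apply Lemma~\ref{lem:cover} to the set of their means. By hypothesis the second outcome is impossible. So we can choose a random such layout $\mathcal L_i$, with mean $\beta_i$, such that $\EE\beta_i\le2\mu_{B_i}$. Make these choices independently, and substitute the pattern of $\mathcal L_i$ for each vertex $i$ of $J$. This gives a layout in $S$ of the required rank and depth.

For $i\ne j$, the sum of the errors between the blocks of $\mathcal L_i$ and those of $\mathcal L_j$ is $k'^2$ times the probability that $g(a,b)\ne J(i,j)$, where $a\sim\beta_i$ and $b\sim\beta_j$ are independent. Its expectation is at most $4k'^2\err_{ij}$. The sum of the errors within each $\mathcal L_i$ is at most $k'\eps'$. Adding, and dividing by $kk'$, we find that the expected error is at most $4k'\eps+\eps'$.
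\end{proof}

\begin{lemma}\label{lem:repeat}
Let $r,m\ge1$ be integers. Suppose that every subset of $S$ of depth at most $(m-1)(t+1)$ has a layout of rank $r$, depth at most $t$ and error at most $\eps$. Then $S$ has a layout of rank $mr$, depth at most $m(t+1)$ and error at most $2^{m(r+2)}\eps$.
\end{lemma}

\begin{proof}
Put $q=2^{r+2}$. By induction and Lemma~\ref{lem:sub}, for $i=1,\ldots,m$ there is a layout in $S$ of rank $ir$, depth at most $i(t+1)-1$ and error at most $(1+q+\cdots+q^{i-1})\eps\le q^i\eps$.
\end{proof}

The next lemma is our only tool for reducing the error. In it, $f_i(u)$ should be read as a prediction of the adjacency between $u$ and the set $P_i$, where $*$ means that no prediction is made.

\begin{lemma}\label{lem:straight}
Let $S$ have a layout with $k\ge2$ blocks $B_i$, mean $\beta$ and error at most $\delta$, and let $0<z\le\delta/k$. Suppose that for each $i$ there is a random pair $(P_i,f_i)$, where $\emptyset\ne P_i\subseteq B_i$ and $f_i\colon S\to\{0,1,*\}$, such that $\EE\mu_{P_i}\le2\mu_{B_i}$, and such that in every outcome:
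\begin{itemize}
\item $P_i$ has depth at most $\tau$ in $B_i$;
\item $\beta(\{u:f_i(u)=*\})\le\delta/k$; and
\item $\beta(\{u:f_i(u)=1-g(a,u)\})\le z$ for each $a\in P_i$.
\end{itemize}
Then $S$ has a layout with $k/2$ blocks and error at most $32kz$, whose depth exceeds that of the given layout by at most $\tau+1$.
\end{lemma}

\begin{proof}
Let $J$ be the pattern, and choose the pairs $(P_i,f_i)$ independently. For $i\ne j$, take $a\in P_i$ and $u\in P_j$ uniformly and independently. Let $x_{ij}$ be the probability that $f_i(u)\ne J(i,j)$, and let $y_{ij}$ be the probability that $f_i(u)=1-g(a,u)$. Put $X=\frac1k\sum_{i\ne j}x_{ij}$ and $Y=\frac1k\sum_{i\ne j}y_{ij}$.

For each $i$ we have $\sum_{j\ne i}\EE\mu_{P_j}\le2k\beta$, and so $\EE Y\le2kz\le2\delta$. If $f_i(u)\ne J(i,j)$, then either $f_i(u)=*$, or $f_i(u)=1-g(a,u)$, or $g(a,u)\ne J(i,j)$. These three events contribute at most $2\delta$, $2\delta$ and $4\delta$ to $\EE X$, so $\EE X\le8\delta=1/8$. Hence $8X+Y/(2kz)$ has expectation at most two, and we may fix an outcome with $X\le1/4$ and $Y\le4kz$.

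Choose a set $I$ of $k/2$ indices $j$ with $\sum_{i\ne j}x_{ij}\le1/2$. For $j\in I$, let $Q_j$ be the set of $u\in P_j$ such that $f_i(u)=J(i,j)$ for all $i\ne j$. Then $|Q_j|\ge|P_j|/2$. Let $i,j\in I$ be distinct. If $a\in Q_i$ and $u\in Q_j$ satisfy $g(a,u)\ne J(i,j)$, then $f_i(u)=1-g(a,u)$. So the error between $Q_i$ and $Q_j$ is at most $4y_{ij}$. The layout with pattern $J[I]$ and blocks $Q_j$ therefore has error at most $8Y\le32kz$.
\end{proof}

\section{Using near-twins}

We need Haussler's packing theorem~\cite{Haussler}:

\begin{theorem}\label{thm:haussler}
Let $\mathcal F$ be a family of subsets of a finite set, with VC-dimension at most $d$. Let $\beta$ be a probability distribution on that set, and let $0<z\le1$. If the symmetric difference of every two distinct members of $\mathcal F$ has $\beta$-measure more than $z$, then $|\mathcal F|\le e(d+1)(2e/z)^d$.
\end{theorem}

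\begin{lemma}\label{lem:twins}
Let $\emptyset\ne R\subseteq V(G)$, let $\beta$ be a probability distribution on $V(G)$, and let $\rho\ge6$. There are disjoint subsets of $R$, together containing at least half of $R$, such that each of them, $P$ say, has depth at most $2d\rho+1$ in $R$ and satisfies
\[
\beta(\{u:g(a,u)\ne g(a',u)\})\le2^{-\rho}\qquad\text{for all }a,a'\in P.
\]
\end{lemma}

\begin{proof}
Call the left side of the display the distance between $a$ and $a'$. Take a maximal subset of $R$ with pairwise distances more than $2^{-\rho-1}$, and assign each vertex of $R$ to a nearest member. This partitions $R$ into sets of diameter at most $2^{-\rho}$. Since $e(d+1)\le(2e)^d$ and $8e^2<2^6$, Theorem~\ref{thm:haussler} shows that there are at most $(8e^22^\rho)^d\le2^{2d\rho}$ parts. Discard those of size less than $2^{-2d\rho-1}|R|$.
\end{proof}

With Lemma~\ref{lem:straight}, this makes a layout as accurate as we wish, at a cost.

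\begin{lemma}\label{lem:clean}
Let $r\ge1$ and $h\ge0$. If $S$ has a layout of rank $r$, depth at most $t$ and error at most $\delta$, then it has a layout of rank $r-1$, depth at most $t+2d(h+r+7)$ and error at most $2^{-h}$.
\end{lemma}

\begin{proof}
Let $\beta$ be the mean of the layout, and put $\rho=h+r+6$. Apply Lemma~\ref{lem:twins} to each block $B_i$, and let $P_i$ be one of the resulting sets, chosen with probability proportional to its size. Then $\EE\mu_{P_i}\le2\mu_{B_i}$. Choose $a_i\in P_i$ and let $f_i(u)=g(a_i,u)$. Now apply Lemma~\ref{lem:straight} with $z=2^{-\rho}$ and $\tau=2d\rho+1$.
\end{proof}

\begin{lemma}\label{lem:boost}
Let $r\ge3$ and $m\ge2$ be integers, let $t\ge0$, and put $t'=t+9dmr$. Suppose that every subset of $S$ of depth at most $mt'$ has a layout of rank $r$, depth at most $t$ and error at most $\delta$. Then $S$ has a layout of rank $m(r-1)$, depth at most $mt'$ and error at most $\delta/2$.
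\end{lemma}

\begin{proof}
Let $h=m(r+1)+7$. Since $r\ge3$ and $m\ge2$, we have $2d(h+r+7)+1\le9dmr$. By Lemma~\ref{lem:clean}, every subset of $S$ of depth at most $mt'$ has a layout of rank $r-1$, depth at most $t'-1$ and error at most $2^{-h}$. Now Lemma~\ref{lem:repeat} gives the required layout, with error at most $2^{m(r+1)-h}=\delta/2$.
\end{proof}

We deduce a version of Theorem~\ref{thm:layout} with an extra logarithmic factor. It will start the iteration.

\begin{lemma}\label{lem:start}
For every integer $N\ge1$, every nonempty $S\subseteq V(G)$ has a layout of rank $N$, depth at most $2^9dN\log(2N)$ and error at most $\delta/2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:twins} with $R=S$, $\beta=\mu_S$ and $\rho=17$. Let $P$ be one of the resulting sets, let $a\in P$, and let $Q$ be the larger of $S\cap N(a)$ and $S\setminus N(a)$. With the appropriate two-vertex pattern, $P$ and $Q$ form a layout of rank one, depth at most $35d$ and error at most $2^{-16}$. Since $S$ was arbitrary, Lemma~\ref{lem:repeat} with $m=3$ shows that every nonempty set has a layout of rank three, depth at most $108d$ and error at most $2^{-7}=\delta/2$.

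This is the case $i=0$ of the following statement: every nonempty set has a layout of rank $2^i+2$, depth at most $t_i:=2^id(108+54i)$ and error at most $\delta/2$. The general case follows by induction from Lemma~\ref{lem:boost} with $m=2$, because $2(t_i+18d(2^i+2))\le t_{i+1}$. Take $i=\lceil\log N\rceil$. Then $t_i\le324dN\log(2N)$, and we may discard blocks to make the rank exactly $N$.
\end{proof}

\section{Lowering the dimension}

We now define the approximate dimension on which the induction runs. It is a form of the VC-dimension of a partial concept class~\cite{AHHM}.

Let $S\subseteq V(G)$ be nonempty. A \emph{mask} on $S$ assigns a set $M(a)\subseteq S$ to each $a\in S$. We think of $g(a,u)$ as visible only when $u\in M(a)$. The \emph{defect} of the mask is $\max_{a\in S}|S\setminus M(a)|/|S|$. A set $T\subseteq S$ is \emph{$M$-shattered} if for each $Y\subseteq T$ there exists $a\in S$ with $T\subseteq M(a)$ and $N(a)\cap T=Y$. For $j\ge0$, we call $M$ a \emph{$j$-mask} if no set of $j+1$ vertices is $M$-shattered.

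Thus $V(G)$ has a $d$-mask of defect zero. If $S$ has a $j$-mask of defect at most $\eta$, then by restriction every subset of depth at most $t$ has a $j$-mask of defect at most $2^t\eta$.

Given $M$, say that $v\in S$ \emph{splits} $P\subseteq S$ if there exist $a_0,a_1\in P$ with $v\in M(a_0)\cap M(a_1)$, $g(a_0,v)=0$ and $g(a_1,v)=1$. If $M$ is a $0$-mask, then no vertex splits any set.

\begin{lemma}\label{lem:drop}
Let $j\ge1$, let $M$ be a $j$-mask on $S$ of defect at most $\eta$, and let $\beta$ be a probability distribution on $S$. Let $\emptyset\ne R\subseteq S$, $\varphi>0$ and $\rho\ge6$. Then either
\begin{itemize}
\item there exists $P\subseteq R$, of depth at most $2d\rho+1$ in $R$, such that the set of vertices that split $P$ has $\beta$-measure at most $\varphi$; or
\item there exists $U\subseteq R$ with $|U|\ge\varphi|R|/2$ that has a $(j-1)$-mask of defect at most $2\eta|S|/|U|+2^{2-\rho}/\varphi$.
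\end{itemize}
\end{lemma}

\begin{proof}
Suppose the first outcome fails. Apply Lemma~\ref{lem:twins} to $R$ and the distribution $\mu_R$, and call the resulting sets \emph{parts}. A vertex chosen from $\beta$ splits any given part with probability more than $\varphi$. So there exists $v\in S$ such that the union $U$ of the parts split by $v$ has size at least $\varphi|R|/2$.

For each $a\in U$, choose $a_0,a_1$ in the part containing $a$ which show that $v$ splits this part. Define
\[
M'(a):=\{u\in U\cap M(a_0)\cap M(a_1):\ g(a,u)=g(a_0,u)=g(a_1,u)\}.
\]
Then $|U\setminus M'(a)|\le2\eta|S|+2^{1-\rho}|R|$, which gives the bound on the defect.

Suppose that some set $T\subseteq U$ of size $j$ is $M'$-shattered. No set $M'(a)$ contains $v$, so $v\notin T$. For $Y\subseteq T$, choose $a\in U$ with $T\subseteq M'(a)$ and $N(a)\cap T=Y$. Then $T\cup\{v\}\subseteq M(a_0)\cap M(a_1)$, and the neighbourhoods of $a_0$ and $a_1$ meet $T\cup\{v\}$ in $Y$ and $Y\cup\{v\}$ respectively. Hence $T\cup\{v\}$ is $M$-shattered, a contradiction. So $M'$ is a $(j-1)$-mask on $U$.
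\end{proof}

\section{Iterative sparsification}

Theorem~\ref{thm:layout} is the case $j=d$, $S=V(G)$ of the following.

\begin{theorem}\label{thm:induction}
Let $0\le j\le d$ and $N\ge1$ be integers, and let $S$ have a $j$-mask $M$ of defect at most $2^{-2DN}$. Then $S$ has a layout of rank $N$, depth at most $(j+1)\Delta N$ and error at most $(1-2^{-N})\delta$.
\end{theorem}

\begin{proof}
We use induction on $j$, and for fixed $j$ induction on $N$. If $N\le d\Delta$, then $\log(2N)\le17+3\log d\le17d$. In this case Lemma~\ref{lem:start} gives a layout of rank $N$, depth at most $\Delta N/4$ and error at most $\delta/2$. So we may assume that $N>d\Delta$.

Put $E:=(j+\frac14)\Delta$. Call an integer $\Lambda$ \emph{attainable} if $S$ has a layout of rank $\Lambda$, depth at most $E\Lambda$ and error at most $3\delta/4$. By the same application of Lemma~\ref{lem:start}, $d\Delta$ is attainable. Let $\Lambda$ be the largest attainable integer less than $N$. Then $\Lambda\ge d\Delta$.

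By Lemma~\ref{lem:clean} with $h=\Lambda$, there is a layout in $S$ of rank $\Lambda-1$, depth at most $(E+5d)\Lambda$ and error at most $2^{-\Lambda}$. Let its blocks be $B_i$ and its mean be $\beta$. Put $\tau:=\Delta\Lambda/64=2^{10}d^2\Lambda$, and note that
\begin{equation}\label{eq:depth}
(E+5d)\Lambda+\tau\le(j+\tfrac12)\Delta\Lambda\le DN.
\end{equation}
Say that a nonempty set $P\subseteq S$ is \emph{calm} if the set of vertices that split it has $\beta$-measure at most $2^{-2\Lambda}$. Say that $i$ is \emph{settled} if there is a random set $P_i\subseteq B_i$, always calm and of depth at most $\tau$ in $B_i$, with $\EE\mu_{P_i}\le2\mu_{B_i}$.

\begin{claim}\label{cl:settled}
If at least half of the indices are settled, then the theorem holds.
\end{claim}

\begin{proof}
Keep $k:=2^{\Lambda-2}$ blocks with settled indices. They form a layout with error at most $2^{1-\Lambda}\le\delta$ and mean $\beta'\le2\beta$. For $u\in S$, let $f_i(u)=*$ if $u$ splits $P_i$. Otherwise, let $f_i(u)$ be the common value of $g(a,u)$ over all $a\in P_i$ with $u\in M(a)$, or $0$ if there is no such $a$. Since $P_i$ is calm,
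\[
\beta'(\{u:f_i(u)=*\})\le2^{1-2\Lambda}\le\delta/k.
\]
If $a\in P_i$ and $f_i(u)=1-g(a,u)$, then $u\notin M(a)$. By~\eqref{eq:depth}, every block has depth at most $DN$ in $S$, and so
\[
\beta'(S\setminus M(a))\le2^{DN}2^{-2DN}=2^{-DN}\le\delta/k.
\]
Hence Lemma~\ref{lem:straight} applies with $z=2^{-DN}$. It gives a layout in $S$ of rank $\Lambda-3$ and error at most $2^{\Lambda+3-DN}$. Its depth is at most
\[
(j+\tfrac12)\Delta\Lambda+1\le(j+1)\Delta(\Lambda-3)-1,
\]
where we used that $3(j+1)\Delta+2\le6d\Delta+2\le8\Lambda\le\Delta\Lambda/2$.

Let $N':=N-\Lambda+3$, so that $1\le N'<N$. Let $W$ be a subset of a block of the new layout, containing at least half of that block. Then $W$ has depth at most $D(\Lambda-3)$ in $S$, and so it has a $j$-mask of defect at most $2^{-2DN'}$. By induction on $N$, it has a layout of rank $N'$, depth at most $(j+1)\Delta N'$ and error at most $(1-2^{-N'})\delta$. By Lemma~\ref{lem:sub}, $S$ has a layout of rank $N$, depth at most $(j+1)\Delta N$ and error at most
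\[
2^{N+8-DN}+(1-2^{-N'})\delta\le2^{-N}\delta+(1-2^{1-N})\delta=(1-2^{-N})\delta.
\]
This proves Claim~\ref{cl:settled}.
\end{proof}

If $j=0$, then every block is calm, every index is settled, and we are done. So we may assume that $j\ge1$ and that there is a set $I$ of $2^{\Lambda-2}$ indices that are not settled. By Lemma~\ref{lem:cover}, for each $i\in I$ there exists $W_i\subseteq B_i$ with $|W_i|\ge|B_i|/2$ such that
\begin{equation}\label{eq:nocalm}
\text{no calm subset of $W_i$ has depth at most $\tau$ in $B_i$.}
\end{equation}
Put $L:=\lceil64\Lambda/\Delta\rceil$ and $m:=2d$. Since $\Lambda\ge d\Delta$, we have $L\le65\Lambda/\Delta$, and therefore
\begin{equation}\label{eq:params}
L\ge64d,\qquad \Lambda\le\Delta L/64,\qquad DL\le130d\Lambda,\qquad mL\le\Lambda/(8d).
\end{equation}

\begin{claim}\label{cl:short}
Let $i\in I$, and let $R\subseteq W_i$ have depth at most $262d^2\Lambda$ in $B_i$. Then $R$ has a layout of rank $L$, depth at most $j\Delta L+2\Lambda+1$ and error at most $\delta$.
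\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:drop} with $\varphi=2^{-2\Lambda}$ and $\rho=2DL+2\Lambda+3$. By~\eqref{eq:params}, $\rho\le263d\Lambda$. A set $P$ as in the first outcome would be calm, and its depth in $B_i$ would be at most
\[
262d^2\Lambda+2d\rho+1\le789d^2\Lambda\le\tau,
\]
contrary to~\eqref{eq:nocalm}. So the second outcome holds, and provides a set $U$ of depth at most $2\Lambda+1$ in $R$. The depth of $U$ in $B_i$ is at most $\tau$, so by~\eqref{eq:depth} its depth in $S$ is at most $DN$. Hence $U$ has a $(j-1)$-mask of defect at most
\[
2^{1-DN}+2^{2+2\Lambda-\rho}=2^{1-DN}+2^{-2DL-1}\le2^{-2DL},
\]
since $N>\Lambda\ge8L$. By induction on $j$, the set $U$ has a layout of rank $L$, depth at most $j\Delta L$ and error at most $\delta$. Regarding it as a layout in $R$ proves Claim~\ref{cl:short}.
\end{proof}

\begin{claim}\label{cl:long}
Let $i\in I$, and let $W\subseteq W_i$ with $|W|\ge|W_i|/2$. Then $W$ has a layout of rank $m(L-1)$, depth at most $(j+\frac1{16})\Delta mL$ and error at most $\delta/2$.
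\end{claim}

\begin{proof}
Let $t=j\Delta L+2\Lambda+1$ and $t'=t+9dmL$. By~\eqref{eq:params}, $2\Lambda+1\le3\Delta L/64$. Also $9dm=18d^2\le\Delta/64$. Thus $t'\le(j+\frac1{16})\Delta L\le DL$, and so $mt'\le260d^2\Lambda$. Since $W$ has depth at most two in $B_i$, Claim~\ref{cl:short} applies to every subset of $W$ of depth at most $mt'$. Now Lemma~\ref{lem:boost} proves Claim~\ref{cl:long}.
\end{proof}

The sets $W_i$ $(i\in I)$ form a layout in $S$ of rank $\Lambda-2$, depth at most $(E+5d)\Lambda+1$ and error at most $2^{3-\Lambda}$. By Claim~\ref{cl:long} and Lemma~\ref{lem:sub}, $S$ has a layout $\mathcal L$ of rank
\[
\Lambda':=\Lambda-2+m(L-1).
\]
Its error is at most $2^{mL+5-\Lambda}+\delta/2\le3\delta/4$, by~\eqref{eq:params}. Its depth is at most
\[
(E+5d)\Lambda+2+(j+\tfrac1{16})\Delta mL
=E\Lambda'+(5d\Lambda+2)+E(m+2)-\tfrac3{16}\Delta mL.
\]
Again by~\eqref{eq:params},
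\[
5d\Lambda+2\le6d\Lambda\le\tfrac3{64}\Delta mL
\qquad\text{and}\qquad
E(m+2)\le4d\Delta m\le\tfrac1{16}\Delta mL.
\]
So $\mathcal L$ has depth at most $E\Lambda'$, and $\Lambda'$ is attainable. Since $\Lambda'>\Lambda$, the choice of $\Lambda$ implies that $\Lambda'\ge N$. On the other hand, $\Lambda'\le\Lambda+mL\le(1+\frac1{8d})N$, and so
\[
E\Lambda'\le(j+\tfrac14)\left(1+\tfrac1{8d}\right)\Delta N\le(j+1)\Delta N.
\]
By keeping $2^N$ suitable blocks of $\mathcal L$, we obtain a layout of rank $N$, depth at most $(j+1)\Delta N$ and error at most $3\delta/4\le(1-2^{-N})\delta$. This proves Theorem~\ref{thm:induction}.
\end{proof}

\section{Corollaries}\label{sec:cor}

We now deduce the results of the introduction. We keep the notation $D=2^{16}d^2(d+1)\le2^{17}d^3$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=|G|$; we may assume that $n\ge2$. Let $N\ge0$ be the largest integer with $2^{(D+7)N}\le n$. Since $4(D+7)\le2^{20}d^3$, it is enough to find a homogeneous set of size at least $2^{(N+1)/4}$. If $N\le2$ then any two vertices will do, so let $N\ge3$ and $k=2^N$.

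Take the layout given by Theorem~\ref{thm:layout}, with pattern $J$, and choose a vertex $v_i$ from each block uniformly and independently. Call an unordered pair $\{i,j\}$ of distinct indices bad if $v_i=v_j$ or $g(v_i,v_j)\ne J(i,j)$. Each block has size at least $nk^{-D}\ge k^7$, so the expected number of bad pairs is at most $k^{-5}/2+\delta k/2\le k/2$. Fix an outcome with at most $k/2$ bad pairs, and delete one index from each. The remaining vertices $v_i$ induce a cograph with at least $k/2$ vertices. This has a homogeneous set of size at least $2^{(N-1)/2}\ge2^{(N+1)/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rodl}]
Let $n=|G|\ge1$, and let $k=2^N$ be the smallest power of two that is at least $2^{13}\eps^{-2}$. Then $k\le\eps^{-16}$. Put $s=nk^{-D}\ge\eps^{16D}n$. Since $b\ge16D+4$, a single vertex will do if $s<16$. So assume that $s\ge16$; it suffices to find an $\eps$-restricted set of size at least $s/4$.

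Take the layout of rank $N$ given by Theorem~\ref{thm:layout}. At least $k/2$ indices $i$ satisfy $\sum_{j\ne i}\err_{ij}\le1$. Among them is a homogeneous set $I$ of the pattern, of size $m\ge\sqrt{k/2}\ge64/\eps$. Call two distinct vertices of $G$ a bad pair if they are adjacent when $I$ is stable, or nonadjacent when $I$ is a clique. Let $\nu=\frac1m\sum_{i\in I}\mu_{B_i}$. Two independent samples from $\nu$ form a bad pair with probability at most $2/m$, and $\nu(v)\le1/s$ for every vertex $v$.

Let $X$ contain each vertex $v$ independently with probability $s\nu(v)$. By Chebyshev's inequality, $|X|<s/2$ with probability at most $4/s\le1/4$. By Markov's inequality, $X$ includes more than $4s^2/m$ ordered bad pairs with probability at most $1/2$. So we may fix $X$ with $|X|\ge s/2$ that includes at most $16|X|^2/m$ ordered bad pairs. Let $Z$ be the set of vertices of $X$ that form a bad pair with at most $32|X|/m$ vertices of $X$. Then $|Z|\ge|X|/2\ge s/4$, and $32|X|/m\le\eps|Z|$. Thus $Z$ is $\eps$-restricted.
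\end{proof}

For Theorem~\ref{thm:bigraph} we use a standard observation.

\begin{lemma}\label{lem:bigraph}
Let $H$ have bipartition $(A,B)$. If $G$ has a shattered set of size $|A|+\lceil\log|H|\rceil$, then $G$ contains a bi-induced copy of $H$.
\end{lemma}

\begin{proof}
Identify $A$ with a subset of the shattered set. For each $Y\subseteq A$, there are at least $|H|$ vertices $a$ of $G$ with $N(a)\cap A=Y$. So we can choose distinct images for the vertices of $B$ one at a time, avoiding $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bigraph}]
By Lemma~\ref{lem:bigraph}, $G$ has VC-dimension at most $2|H|$. Apply Theorem~\ref{thm:main} with $d=2|H|$.
\end{proof}

Finally, here is the random construction showing that $c(d)\le6/d$. We may assume that $d\ge7$. Let $s=\lceil d/2\rceil$, and take a random graph on $n$ vertices with edge probability $n^{-3/s}$. By first moment calculations, with probability tending to one it has no $K_{s,s}$ subgraph, and its stable sets have size $O(n^{3/s}\log n)$. Its cliques then have size less than $2s$. By Lemma~\ref{lem:bigraph}, its VC-dimension is less than $s+\lceil\log(2s)\rceil\le2s$, and hence at most $d$. Combining this with Theorem~\ref{thm:main} gives
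\[
2^{-20}d^{-3}\le c(d)\le6d^{-1}.
\]
We leave open whether $c(d)$ has order $1/d$.

\begin{thebibliography}{99}

\bibitem{AHHM}
N.~Alon, S.~Hanneke, R.~Holzman, and S.~Moran.
A theory of PAC learnability of partial concept classes.
In \emph{62nd IEEE Symposium on Foundations of Computer Science (FOCS 2021)}.

\bibitem{CST}
A.~Chernikov, S.~Starchenko, and M.~E.~M. Thomas.
Ramsey growth in some NIP structures.
\emph{J. Inst. Math. Jussieu}, 20:1--29, 2021.

\bibitem{EH}
P.~Erd\H{o}s and A.~Hajnal.
Ramsey-type theorems.
\emph{Discrete Appl. Math.}, 25:37--52, 1989.

\bibitem{FPS}
J.~Fox, J.~Pach, and A.~Suk.
Erd\H{o}s--Hajnal conjecture for graphs with bounded VC-dimension.
\emph{Discrete Comput. Geom.}, 61:809--829, 2019.

\bibitem{FS}
J.~Fox and B.~Sudakov.
Induced Ramsey-type theorems.
\emph{Adv. Math.}, 219:1771--1800, 2008.

\bibitem{Haussler}
D.~Haussler.
Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension.
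\emph{J. Combin. Theory Ser. A}, 69:217--232, 1995.

\bibitem{HZZ}
S.~Huang, Y.~Zhou, and Y.~Zhou.
The Erd\H{o}s--Hajnal property for paths.
arXiv:2611.01963, 2026.

\bibitem{LS}
L.~Lov\'asz and B.~Szegedy.
Regularity partitions and the topology of graphons.
In \emph{An Irregular Mind}, pages 415--446. Springer, 2010.

\bibitem{Nguyen}
T.~H. Nguyen.
Erd\H{o}s--Hajnal for excluding paths.
arXiv:2610.24887, 2026.

\bibitem{density4}
T.~Nguyen, A.~Scott, and P.~Seymour.
Induced subgraph density. IV. New graphs with the Erd\H{o}s--Hajnal property.
arXiv:2307.06455, 2023.

\bibitem{density6}
T.~Nguyen, A.~Scott, and P.~Seymour.
Induced subgraph density. VI. Bounded VC-dimension.
\emph{Adv. Math.}, 482:110601, 2025.

\bibitem{SWZ}
S.~Sun, Y.~Wang, and J.~Zeng.
A single-exponential Erd\H{o}s--Hajnal bound for graphs of bounded VC-dimension.
arXiv:2607.09049, 2026.

\end{thebibliography}

\end{document}
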